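\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\Cend}{\mathrm{Cend}}
\newcommand{\gc}{\mathrm{gc}}
\newcommand{\oc}{\mathrm{oc}}
\newcommand{\spc}{\mathrm{spc}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
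\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Infinite irreducible Lie conformal algebras]{Infinite irreducible subalgebras\\ of the general Lie conformal algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\em Keywords:} Lie conformal algebra, irreducible subalgebra, finite module, superinvolution, functional identity}
\thanks{{\em 2020 Mathematics Subject Classification:} Primary 17B69; Secondary 16R60, 17B60, 17B65.}

\begin{abstract}
We prove the conjecture of Boyallian, Kac and Liberati that every infinite subalgebra of the Lie conformal algebra $\gc_N$ acting irreducibly on $\CC[\partial]^N$ is of general linear, orthogonal or symplectic type, and we classify these subalgebras up to isomorphism. We also prove the analogue of the conjecture for superalgebras and determine all infinite simple Lie conformal superalgebras that have a nontrivial finite module.
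\end{abstract}

\maketitle

\section{Introduction}

The paper \cite{BKL} by Boyallian, Kac and Liberati asks which subalgebras of the associative conformal algebra $\Cend_N$, and of the Lie conformal algebra $\gc_N$, act irreducibly on $\CC[\partial]^N$. The irreducible subalgebras of $\gc_N$ that are {\em finite}, i.e., finitely generated over $\CC[\partial]$, were already known from \cite{CK,DK}. For {\em infinite} subalgebras, two conjectures are stated in \cite{BKL}. The associative one, which goes back to Kac, was proved by Kolesnikov \cite{Ko}. Here we prove the Lie one.

To state it, we realize $\Cend_N$ as the space of $N\times N$ matrices $a(s,t)$ over $\CC[s,t]$, with $\partial$ acting as multiplication by $s-t$. (In the variables of \cite{BKL}, $t=x$ and $s=x+\partial$.) The algebra $\gc_N$ is the same space with the bracket
\[
[a_\lambda b]=a(s,s+\lambda)\,b(s+\lambda,t)-b(s,t-\lambda)\,a(t-\lambda,t).
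\]
Put $a^\dagger(s,t)=a(-t,-s)^T$ and, for matrices in one variable, $P^\dagger(x)=P(-x)^T$. A matrix $P\in M_N(\CC[x])$ with $\det P\ne0$ determines the following subalgebras, where $a$ ranges over $\Cend_N$:
\begin{align*}
\gc_{N,P}&=\{aP(t)\},\\
\oc_{N,P}&=\{(a-a^\dagger)P(t)\}\quad\mbox{if }P^\dagger=P,\\
\spc_{N,P}&=\{(a+a^\dagger)P(t)\}\quad\mbox{if }P^\dagger=-P.
\end{align*}

\begin{conjecture}[\cite{BKL}]
Every infinite subalgebra of $\gc_N$ that acts irreducibly on $\CC[\partial]^N$ is conjugate, by an automorphism of $\gc_N$, to some $\gc_{N,P}$, $\oc_{N,P}$ or $\spc_{N,P}$.
\end{conjecture}

The closest earlier results that we know of assume the presence of a copy of $\mathfrak{sl}_2$. De Sole and Kac \cite{DSK} classified the irreducible subalgebras normalized by the $\mathfrak{sl}_2$-part of a Virasoro element, and Zelmanov \cite{Z} treated simple algebras containing the current algebra $\mathrm{Cur}\,\mathfrak{sl}_2$. As far as we know, the general case has remained open.

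Our approach has parallels in the work of Bahturin, Bre\v{s}ar and Kochetov \cite{BBK} on gradings of finitary Lie algebras. The three series above resemble the three series of finitary simple Lie algebras \cite{Bar,BaSt}: the algebra $U\otimes\Pi$ of finite rank operators is replaced by the tensor product of the column space $\CC[s]^N$ and the row module of $P(t)$. In \cite{BBK}, a question about a Lie algebra is transferred to the associative algebra that it generates, where it can be answered by structure theory. The transfer rests on functional identities, and these are solved by elimination. One inserts a fixed multiplier at two different places of an identity and subtracts the results, so that the terms which do not distinguish the two places disappear (see \cite[Section 4]{BBK} and, for the general theory, \cite{FI}).

In a conformal algebra, differentiation with respect to $\lambda$ can serve as such a multiplier. We expand a long commutator into products of left and right multiplications and eliminate all terms but two. It turns out that a Lie subalgebra is invariant under sufficiently high derivatives of certain two-sided multiplications by elements of its associative envelope. For a finite subalgebra this says nothing, since high derivatives annihilate it. An infinite irreducible subalgebra, on the other hand, is forced to be the whole envelope or the set of its skew-symmetric elements. The argument is not affected by signs, so we carry it out for superalgebras, where a queer and a periplectic series appear as well.

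Section \ref{sGen} fixes the notation. In Section \ref{sAssoc}, we describe the possible associative envelopes, their isomorphisms and their superinvolutions. We start there from Kolesnikov's theorem, which is the only deep result that we use without proof. The elimination is performed in Section \ref{sElim} (Theorem \ref{tElim}).

In Section \ref{sLie}, we classify the infinite irreducible Lie conformal superalgebras (Theorem \ref{tMain}); the conjecture is the purely even case (Corollary \ref{cBKL}). We then show that isomorphisms between these superalgebras come from their envelopes (Theorem \ref{tIso}), in analogy with Herstein's Lie map conjectures. For Lie conformal algebras, this gives the isomorphism classes and all finite irreducible modules (Corollaries \ref{cIso} and \ref{cMod}). Finally, we describe, modulo a nilpotent ideal, any Lie conformal superalgebra with a finite faithful module (Theorem \ref{tStr}).

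\section{Generalities on conformal algebras}\label{sGen}

The ground field is $\CC$, and $\ii=\sqrt{-1}$. The partial derivative with respect to a variable $y$ is denoted by $D_y$. A polynomial with coefficients in a vector space takes all its values in a given subspace if and only if its coefficients lie in that subspace, and then the same holds for its derivatives. We will use this without comment, regarding $\lambda,\mu,\ldots$ either as indeterminates or as complex numbers.

\begin{lemma}\label{lTrans}
Let $Y$ be a finite-dimensional vector space. Every translation invariant subspace of $Y[y_1,\ldots,y_n]$ is invariant under all $D_{y_i}$. If $X_0\supset X_1\supset\cdots$ are nonzero translation invariant subspaces, then some nonzero $c\in Y$ belongs to all of them.
\end{lemma}

\begin{proof}
For the first assertion, regard $f(y+h)$ as a polynomial in $h$. It follows that the spaces $X_k\cap Y$ are nonzero. They form a descending chain in $Y$, which must stabilize.
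\end{proof}

We refer to \cite{K} for the basic theory of conformal algebras and their modules. A {\em conformal algebra} is a $\CC[\partial]$-module $\cA$ with a bilinear product $\cA\times\cA\to\cA[\lambda]$ such that $(\partial a)_\lambda b=-\lambda\,a_\lambda b$ and $a_\lambda\partial b=(\partial+\lambda)a_\lambda b$. It is {\em associative} if $a_\lambda(b_\mu c)=(a_\lambda b)_{\lambda+\mu}c$. Subalgebras, ideals and submodules are required to be $\CC[\partial]$-submodules, and homomorphisms to be $\CC[\partial]$-linear. We write $X\cdot Y$ for the $\CC[\partial]$-span of the coefficients of all $a_\lambda b$ with $a\in X$, $b\in Y$.

The word {\em graded} will mean $\mathbb{Z}_2$-graded, and $|a|$ is the parity of a homogeneous element $a$. The algebra $\cA$ is {\em (graded) simple} if $\cA\cdot\cA\ne0$ and its only (graded) ideals are $0$ and $\cA$; then $\cA\cdot\cA=\cA$. If $\cA$ is graded and associative, then $\cA^\op$ denotes the same module with the associative product
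\[
a\circ_\lambda b=(-1)^{|a||b|}\,b_{-\lambda-\partial}\,a,
\]
and $\cA^{(-)}$ denotes the Lie conformal superalgebra with the bracket $[a_\lambda b]=a_\lambda b-a\circ_\lambda b$. A {\em superinvolution} is an even isomorphism $\sigma\colon\cA\to\cA^\op$ with $\sigma^2=\id$. Its skew-symmetric elements form a subalgebra of $\cA^{(-)}$,
\[
\cK(\cA,\sigma)=\{a\in\cA\;|\;\sigma(a)=-a\}=(\id-\sigma)\cA.
\]
For Lie conformal superalgebras, all subalgebras, ideals, modules and submodules are understood to be graded, and all homomorphisms to be even. For associative algebras, we say so explicitly. An {\em antiisomorphism} $\varphi$ satisfies $\varphi(a_\lambda b)=\varphi(b)_{-\lambda-\partial}\varphi(a)$, without signs.

\begin{lemma}\label{lSub}
Let $\cA$, $\cA_1$, $\cA_2$ be graded simple conformal algebras.
\begin{enumerate}
\item[(a)] A graded subalgebra $\cB\subset\cA_1\oplus\cA_2$ that projects onto both summands is either $\cA_1\oplus\cA_2$ or the graph of an even isomorphism. Every proper graded ideal of $\cB$ lies in the kernel of one of the two projections.
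\item[(b)] Let $\pi\colon\cB\to\cA$ be an even surjective homomorphism. If $K_1,\ldots,K_r$ are graded ideals of $\cB$ not contained in $\ker\pi$, then $\pi(K_1\cap\cdots\cap K_r)=\cA$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each $\cB\cap\cA_i$ is a graded ideal of $\cA_i$. If one of them is nonzero, then $\cB=\cA_1\oplus\cA_2$; otherwise $\cB$ is a graph. A graded ideal with two nonzero projections maps onto both summands. In the case of a graph it equals $\cB$, and in the other case it contains $\cA_i\cdot\cA_i=\cA_i$ for $i=1,2$.

(b) We have $\pi(K_i)=\cA$ and $K_1\cdot K_2\subset K_1\cap K_2$. Now use induction on $r$.
\end{proof}

Let $V=\CC[s]^N$, with $\partial$ acting as multiplication by $s$. The conformal endomorphisms of $V$ correspond to the matrices $a\in\Cend_N=M_N(\CC[s,t])$ by the rule
\[
(a_\lambda v)(s)=a(s,s+\lambda)\,v(s+\lambda).
\]
In these terms, $\partial a=(s-t)a$ and
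\begin{equation}\label{eProd}
a_\lambda b=a(s,s+\lambda)\,b(s+\lambda,t),\qquad b_{-\lambda-\partial}\,a=b(s,t-\lambda)\,a(t-\lambda,t).
\end{equation}
The {\em degree} of $a$ is its degree in $t$ when it is written as a polynomial in $s-t$ and $t$. In these variables, $\delta:=D_s+D_t$ is the derivative with respect to $t$. Since $\CC[\partial]$ is Noetherian, for any $\CC[\partial]$-submodule $\cM\subset\Cend_N$ we have
\begin{equation}\label{eFin}
\cM\mbox{ is finite}\iff\mbox{the degree is bounded on }\cM\iff\delta^k\cM=0\mbox{ for some }k.
\end{equation}

Fix a diagonal matrix $J$ with $p$ entries equal to $1$ and $q=N-p$ entries equal to $-1$; when we use block form, the entries $1$ come first. The eigenspaces of $J$ grade $V$, and those of the automorphism $\iota(a)=JaJ$ grade $\Cend_N$. We put $\gc_{p|q}=\Cend_N^{(-)}$, so that $\gc_N=\gc_{N|0}$. A reader interested only in the conjecture may take $J=1$ throughout.

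A subalgebra of $\Cend_N$ is {\em (graded) irreducible} if $V$ has no (graded) submodules other than $0$ and $V$. By our convention, for a subalgebra $\cL\subset\gc_{p|q}$ the word {\em irreducible} refers to graded submodules. The {\em envelope} $\langle\cL\rangle$ is the associative subalgebra of $\Cend_N$ generated by $\cL$. It is graded and has the same graded submodules in $V$ as $\cL$.

For $\alpha\in\CC$, define the {\em shift} $\tau_\alpha(a)=a(s+\alpha,t+\alpha)$. If $C\in\GL_N(\CC[x])$ is even, then
\begin{equation}\label{eConj}
a\mapsto C(s)\,\tau_\alpha(a)\,C(t)^{-1}
\end{equation}
is an even automorphism of $\Cend_N$ and of $\gc_{p|q}$. It is implemented by the map $v\mapsto C(s)v(s+\alpha)$ on $V$, so it preserves irreducibility. Subalgebras related by such an automorphism will be called {\em conjugate}.

\section{Graded irreducible associative conformal algebras}\label{sAssoc}

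For $P\in M_N(\CC[x])$ with $\det P\ne0$, let $\Cend_{N,P}=\{aP(t)\;|\;a\in\Cend_N\}$. This is a left ideal of $\Cend_N$. Clearly, $\Cend_{N,P}=\Cend_{N,P'}$ if and only if $P=EP'$ for some $E\in\GL_N(\CC[x])$.

\begin{theorem}[Kolesnikov \cite{Ko}]\label{tKol}
Every infinite irreducible subalgebra of the associative conformal algebra $\Cend_N$ equals $\Cend_{N,P}$ for some $P$ with $\det P\neq0$.
\end{theorem}

The other ungraded facts in this section are essentially contained in \cite{BKL}. We give short proofs, modelled on the treatment of algebras with minimal ideals in \cite[Section 3]{BBK}, because we need the formulas.

If $f,g\in M_N(\CC[x])$, then $a=f(s)P(t)$ and $b=g(t)P(t)$ belong to $\Cend_{N,P}$, and \eqref{eProd} gives, for any $m\in\Cend_N$,
\begin{equation}\label{eSand}
a_\lambda(m_{-\mu-\partial}\,b)=f(s)\,\widetilde m(s+\lambda,t-\mu)\,g(t)P(t),\quad\mbox{where}\quad\widetilde m=P(s)m.
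\end{equation}

\begin{lemma}\label{lSimple}
The algebra $\Cend_{N,P}$ is simple. The only vector subspaces of $V$ invariant under all operators $a_\lambda$, with $a\in\Cend_{N,P}$ and $\lambda\in\CC$, are $0$ and $V$.
\end{lemma}

\begin{proof}
If $m\ne0$, then the span of the translates of $\widetilde m$ contains a constant matrix $c\ne0$, by Lemma \ref{lTrans}. By \eqref{eSand}, an ideal containing $m$ contains all $f(s)\,c\,g(t)P(t)$, and these span $\Cend_{N,P}$. Likewise, an invariant subspace containing $v\ne0$ contains all $f(s)(Pv)(s+\lambda)$. Hence it contains all $f(s)c$ for some constant vector $c\ne0$, so it equals $V$.
\end{proof}

\subsection{Isomorphisms}

\begin{proposition}\label{pIso}
Let $\psi\colon\Cend_{N,P}\to\Cend_{N',P'}$ be an isomorphism. Then $N=N'$, and there exist $\alpha\in\CC$ and $C,E\in\GL_N(\CC[x])$ such that $P(x+\alpha)=E(x)P'(x)C(x)$ and
\[
\psi(aP(t))=C(s)\,\tau_\alpha(aP(t))\,C(t)^{-1}=C(s)\,\tau_\alpha(a)\,E(t)P'(t)
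\]
for all $a\in\Cend_N$.
\end{proposition}

\begin{proof}
Let $V'=\CC[s]^{N'}$ and let $w$ be a row of $P$. For $\gamma\in\CC$ and $e\in\CC^{N'}$, define a linear map $\Phi\colon V\to V'$ by
\[
\Phi(v)=\psi\big(v(s)w(t)\big)(s,\gamma)\,e.
\]
Choose $\gamma$ and $e$ so that $\Phi\ne0$. Since $a_\lambda(v(s)w(t))=(a_\lambda v)(s)w(t)$, we have $\Phi a_\lambda=\psi(a)_\lambda\Phi$ for all $a\in\Cend_{N,P}$ and $\lambda\in\CC$. By Lemma \ref{lSimple}, $\Phi$ is bijective. By Schur's Lemma for complex spaces of countable dimension, every linear map with this intertwining property is a multiple of $\Phi$. The relation $a_\lambda\partial=(\partial+\lambda)a_\lambda$ shows that $\Phi\partial-\partial\Phi$ is such a map. Hence $\Phi(sv)=(s+\alpha)\Phi(v)$ for some $\alpha\in\CC$. Therefore $N=N'$ and $\Phi(v)=C(s)v(s+\alpha)$ with $C\in\GL_N(\CC[x])$.

Now $\psi(a)_\lambda=\Phi a_\lambda\Phi^{-1}$ gives the first expression for $\psi$. By that expression, the image of $\psi$ is $\Cend_{N,P''}$ with $P''=P(x+\alpha)C^{-1}$. So $P''=EP'$ with $E$ invertible, and the rest follows.
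\end{proof}

We will also need the following uniqueness statement.

\begin{lemma}\label{lScalar}
Let $C_i,E_i\in\GL_N(\CC(x))$. If $C_1(s)\,y\,E_1(t)=C_2(s)\,y\,E_2(t)$ for all $y\in M_N(\CC)$, then $C_2=\kappa C_1$ for some $\kappa\in\CC^\times$.
\end{lemma}

\begin{proof}
We have $(C_1^{-1}C_2)(s)\,y=y\,(E_1E_2^{-1})(t)$. For $y=1$, this shows that the two matrices in parentheses are equal and constant. They commute with all $y$, so they are scalar.
\end{proof}

\subsection{A structure theorem}

From now on, $\cS$ denotes either $M_N(\CC)$ or, if $p=q=n$, its graded subalgebra
\[
\mathsf{Q}(n)=\left\{\begin{pmatrix}y&z\\z&y\end{pmatrix}\;\Big|\;y,z\in M_n(\CC)\right\}.
\]
In both cases, $\cS c\,\cS=\cS$ for every nonzero homogeneous $c\in\cS$, and $\cS v=\CC^N$ for every nonzero homogeneous $v\in\CC^N$. For an even $P\in\cS[x]$ with $\det P\ne0$, put
\[
\cA(\cS,P)=\cS[s,t]\,P(t).
\]
The map $(y,z)\mapsto(y+z,y-z)$ identifies $\mathsf{Q}(n)[s,t]$ with $\Cend_n\oplus\Cend_n$, and $\iota$ interchanges the summands. If $P=\mathrm{diag}(P_1,P_1)$, then $\cA(\mathsf{Q}(n),P)$ becomes $\Cend_{n,P_1}\oplus\Cend_{n,P_1}$. By Lemma \ref{lSimple}, all algebras $\cA(\cS,P)$ are graded simple.

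\begin{theorem}\label{tGr}
Every infinite graded subalgebra $\cA\subset\Cend_N$ that is graded irreducible is conjugate to some $\cA(\cS,P)$.
\end{theorem}

\begin{proof}
If $\cA$ is irreducible, then $\cA=\Cend_{N,P}$ by Theorem \ref{tKol}. Since $\iota(\cA)=\cA$, the $\CC[x]$-span of the rows of $P$ is invariant under right multiplication by $J$. So it has a homogeneous basis, with $p$ even and $q$ odd rows, and we may take $P$ even.

Otherwise, let $U$ be a nonzero proper submodule of $V$. Then $JU$ is a submodule, and $U\cap JU$ and $U+JU$ are graded submodules, so $V=U\oplus JU$. The same applies to any nonzero submodule of $U$, so $U$ is irreducible. The maps $u\mapsto u\pm Ju$ identify the $\CC[\partial]$-module $U$ with the two homogeneous components of $V$. Hence $p=q=n$ and, after an even change of basis, $U$ consists of the vectors $(v,v)$ and $JU$ of the vectors $(v,-v)$. Thus $\cA\subset\mathsf{Q}(n)[s,t]=\Cend_n\oplus\Cend_n$.

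The two projections of $\cA$ coincide, because $\iota(\cA)=\cA$. They are infinite and irreducible, so they equal some $\Cend_{n,P_1}$. By Lemma \ref{lSub}(a), applied with trivial gradings, it remains to rule out that $\cA$ is the graph of an automorphism $\psi$ of $\Cend_{n,P_1}$. In that case $\psi^2=\id$, again because $\iota(\cA)=\cA$. Write $\psi$ as in Proposition \ref{pIso}. Since $\psi(sa)=(s+\alpha)\psi(a)$, we get $\alpha=0$. Then $C^2$ is a scalar by Lemma \ref{lScalar}, and we may assume $C^2=1$. In the coordinates given by $V=U\oplus JU\cong\CC[s]^n\oplus\CC[s]^n$, the operator $J$ interchanges the summands. So the pairs $(v,Cv)$ form a nonzero proper graded submodule, a contradiction.
\end{proof}

\subsection{Superinvolutions}

It follows from \eqref{eProd} that $\dagger$ is an antiautomorphism of $\Cend_N$ and that $aP(t)\mapsto a^\dagger P^\dagger(t)$ is an antiisomorphism from $\Cend_{N,P}$ onto $\Cend_{N,P^\dagger}$. Note also that $(C(s)aE(t))^\dagger=E^\dagger(s)a^\dagger C^\dagger(t)$.

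Given an even map $\sigma$ on a graded subalgebra of $\Cend_N$, let $\varphi$ be equal to $\sigma$ on the even elements and to $\ii\sigma$ on the odd ones. This sets up a bijection between the superinvolutions $\sigma$ and the antiautomorphisms $\varphi$ with $\varphi^2=\iota$. (Such a $\varphi$ commutes with $\iota$, so it is even.)

\begin{df}\label{dAdm}
A matrix $Q\in M_N(\CC[x])$ is {\em admissible} if $\det Q\ne0$ and $Q^\dagger=\kappa QJ$ for some $\kappa\in\CC$.
\end{df}

Applying $\dagger$ once more, we get $Q=\kappa^2JQJ$. So either $\kappa=\pm1$ and $Q$ is even, or $\kappa=\pm\ii$ and $Q$ is odd. In particular, $\Cend_{N,Q}$ is graded. The map $\varphi_Q(m)=Q(s)^{-1}m^\dagger Q(t)$ can be written as
\[
\varphi_Q(aQ(t))=\kappa Ja^\dagger Q(t),
\]
so it is an antiautomorphism of $\Cend_{N,Q}$. Moreover, $\varphi_Q^2(aQ)=\kappa^2JaJQ=\iota(aQ)$. Let $\sigma_Q$ be the corresponding superinvolution, and put
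\[
\cK_Q=\cK(\Cend_{N,Q},\sigma_Q).
\]
We call $\cK_Q$ {\em orthosymplectic} if $Q$ is even and {\em periplectic} if $Q$ is odd. If $J=1$, then $\cK_Q$ is $\oc_{N,Q}$ for $\kappa=1$ and $\spc_{N,Q}$ for $\kappa=-1$.

\begin{proposition}\label{pInv}
If $\cA=\cA(\cS,P)$ has a superinvolution $\sigma$, then $\cS=M_N(\CC)$, and some shift carries $(\cA,\sigma)$ to $(\Cend_{N,Q},\sigma_Q)$ with $Q$ admissible.
\end{proposition}

\begin{proof}
Let $\varphi$ be the antiautomorphism corresponding to $\sigma$. If $\cS=\mathsf{Q}(n)$, then $\varphi$ permutes the two minimal ideals of $\cA$, so $\varphi^2$ preserves each of them. This is impossible, since $\iota$ interchanges them. Thus $\cA=\Cend_{N,P}$.

The map $a^\dagger P^\dagger(t)\mapsto\varphi(aP(t))$ is an isomorphism $\Cend_{N,P^\dagger}\to\Cend_{N,P}$, so Proposition \ref{pIso} gives
\[
\varphi(aP(t))=C(s)\,\tau_\alpha(a^\dagger)\,E(t)P(t),\qquad P^\dagger(x+\alpha)=EPC.
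\]
The number $\alpha$ is determined by the rule $\varphi(sm)=-(t+\alpha)\varphi(m)$. Replacing $\cA$ by $\tau_\gamma(\cA)$ and $\varphi$ by $\tau_\gamma\varphi\tau_{-\gamma}$ changes $\alpha$ to $\alpha+2\gamma$, so we may assume $\alpha=0$. Put $Q=EP$ and $K=CE^\dagger$. Then $\cA=\Cend_{N,Q}$ and
\[
\varphi(aQ(t))=K(s)a^\dagger Q(t),\qquad Q^\dagger=P^\dagger E^\dagger=QK.
\]
The condition $\varphi^2=\iota$ reads $K(s)\,a\,K^\dagger(t)Q(t)=J\,a\,Q(t)J$ for all $a$. By Lemma \ref{lScalar}, $K=\kappa J$. Hence $Q$ is admissible and $\varphi=\varphi_Q$.
\end{proof}

\section{Elimination of terms and invariant subspaces}\label{sElim}

For $a\in\Cend_N$, define operators on $\Cend_N$ by
\[
\sL_a(\lambda)m=a_\lambda m,\qquad\sR_a(\lambda)m=a\circ_\lambda m.
\]
The associativity of $\Cend_N$ and of $\Cend_N^\op$ means that
\begin{equation}\label{eRep}
\sL_a(\lambda)\sL_b(\mu)=\sL_{a_\lambda b}(\lambda+\mu),\qquad
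\sR_a(\lambda)\sR_b(\mu)=\sR_{a\circ_\lambda b}(\lambda+\mu).
\end{equation}
A product of such operators, applied to a fixed $m$, is a polynomial in the parameters. Derivatives of operators are understood in this sense. We write
\[
\nabla=D_\lambda-D_\mu.
\]

\subsection{A preliminary result}

The next lemma says that, for an infinite module, nothing is lost by differentiating two-sided multiplications. It is essential that the order of differentiation may depend on the multipliers in an arbitrary way.

\begin{lemma}\label{lSpan}
Let $\cA$ be as in Theorem \ref{tGr}, let $\cM\subset\cA$ be an infinite graded $\CC[\partial]$-submodule, and let $k\colon\cA\times\cA\to\NN$ be any function. Then $\cA$ is spanned over $\CC$ by the elements
\[
\nabla^{k(a,b)}\,\sL_a(\lambda)\sR_b(\mu)m,\qquad a,b\in\cA,\quad m\in\cM,\quad\lambda,\mu\in\CC.
\]
\end{lemma}

\begin{proof}
We may assume that $\cA=\cA(\cS,P)$. Passing to an infinite homogeneous component, we may also assume that all elements of $\cM$ have the same parity. The matrices $\widetilde m=P(s)m$, $m\in\cM$, form a $\CC[\partial]$-module isomorphic to $\cM$. For $j\ge0$, let $X_j\subset\cS[s,t]$ be the span of the translates of all $\delta^j\widetilde m$. By \eqref{eFin}, $X_j\ne0$. By Lemma \ref{lTrans}, we have $X_{j+1}\subset X_j$, and there is a nonzero $c\in\cS$ that belongs to every $X_j$. This $c$ is homogeneous.

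Take homogeneous $f,g\in\cS[x]$ and put $a=f(s)P(t)$, $b=g(t)P(t)$, $j=k(a,b)$. By \eqref{eSand},
\[
\nabla^j\,\sL_a(\lambda)\sR_b(\mu)m=\pm f(s)\,(\delta^j\widetilde m)(s+\lambda,t-\mu)\,g(t)P(t).
\]
Since $c\in X_j$, the span in question contains $f(s)\,c\,g(t)P(t)$. These elements span $\cA$, because $\cS c\,\cS=\cS$.
\end{proof}

\subsection{The elimination theorem}

Let $\cL$ be any subalgebra of $\gc_{p|q}$. As is customary in the study of Lie homomorphisms, we treat homomorphisms and negatives of antihomomorphisms together. Let $\cB(\cL)$ be the associative subalgebra of $\Cend_N\oplus\Cend_N^\op$ generated by the elements $\hat a=(a,-a)$, $a\in\cL$. For $u=(u',u'')\in\cB(\cL)$, write $\sL_u=\sL_{u'}$ and $\sR_u=\sR_{u''}$. Then
\begin{equation}\label{eAd}
[a_\lambda m]=\big(\sL_{\hat a}(\lambda)+\sR_{\hat a}(\lambda)\big)m\quad\mbox{for all}\quad a\in\cL,\ m\in\Cend_N.
\end{equation}
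For $u,v\in\cB(\cL)$, put
\[
\Gamma_{u,v}(\lambda,\mu)=\sL_u(\lambda)\sR_v(\mu)+\sR_u(\lambda)\sL_v(\mu).
\]

\begin{theorem}\label{tElim}
Let $\cL$ be a subalgebra of $\gc_{p|q}$ and let $\cM\subset\Cend_N$ be a subspace such that $[a_\lambda\cM]\subset\cM$ for all $a\in\cL$ and $\lambda\in\CC$. Then, for any $u,v\in\cB(\cL)$, there exists $k\in\NN$ such that
\begin{equation}\label{eElim}
\nabla^k\,\Gamma_{u,v}(\lambda,\mu)\,\cM\subset\cM\quad\mbox{for all}\quad\lambda,\mu\in\CC.
\end{equation}
\end{theorem}

\begin{proof}
If \eqref{eElim} holds for some $k$, then it holds for all larger $k$. So the required property is preserved by linear combinations in $u$ and in $v$. It is also preserved when $u$ is replaced by $\partial u$, because $\Gamma_{\partial u,v}=-\lambda\Gamma_{u,v}$ and
\[
\nabla^{k+1}(\lambda\Gamma_{u,v})=\lambda\nabla^{k+1}\Gamma_{u,v}+(k+1)\nabla^k\Gamma_{u,v}.
\]
The same goes for $v$. By associativity, $\cB(\cL)$ is spanned over $\CC[\partial]$ by the coefficients of right-normed products of its generators. Hence it suffices to treat the case where $u$ and $v$ are coefficients of the polynomials
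\[
\mathbf{u}=(\hat a_1)_{\lambda_1}\big(\cdots((\hat a_{r-1})_{\lambda_{r-1}}\hat a_r)\cdots\big),\qquad
\mathbf{v}=(\hat a_{r+1})_{\lambda_{r+1}}\big(\cdots((\hat a_{n-1})_{\lambda_{n-1}}\hat a_n)\cdots\big),
\]
with $1\le r<n$ and homogeneous $a_1,\ldots,a_n\in\cL$.

By \eqref{eAd}, the subspace $\cM$ is invariant under the operator
\[
F=\big(\sL_{\hat a_1}(\lambda_1)+\sR_{\hat a_1}(\lambda_1)\big)\cdots\big(\sL_{\hat a_n}(\lambda_n)+\sR_{\hat a_n}(\lambda_n)\big),
\]
and hence under $\Theta F$ for every polynomial $\Theta$ in the commuting derivations $z_i=D_{\lambda_i}$. Expand $F=\sum_XF_X$, where $X$ ranges over the subsets of $\{1,\ldots,n\}$ and $F_X$ has the factor $\sL$ in the positions from $X$ and the factor $\sR$ in the positions from the complement $X^c$. Put $\lambda_X=\sum_{i\in X}\lambda_i$. By \eqref{eProd},
\begin{equation}\label{eFX}
F_Xm=q_X(s,t,\lambda_1,\ldots,\lambda_n)\big(m(s+\lambda_X,\,t-\lambda_{X^c})\big),
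\end{equation}
where $q_X$ is a polynomial whose coefficients are linear operators on $M_N(\CC)$. (The signs in $\sR$ contribute only the operator $y\mapsto JyJ$.) The polynomials $q_X$ do not depend on $m$. Fix a positive integer $d$ greater than their total degrees in $\lambda_1,\ldots,\lambda_n$.

Say that $i$ and $j$ are {\em on the same side of $X$} if both lie in $X$ or both lie in $X^c$. In this case $z_i-z_j$ annihilates $\lambda_X$ and $\lambda_{X^c}$, so in \eqref{eFX} it acts on $q_X$ only. Therefore, $F_X$ is annihilated by any product of $d$ such differences. Let
\[
X_0=\{1,\ldots,r\},\qquad G=F_{X_0}+F_{X_0^c},\qquad\Omega=\prod_{i\le r<j}(z_i-z_j)^d.
\]

\smallskip
{\bf Claim 1}. $\Omega F=\Omega G$.
\smallskip

If every $i\le r$ and every $j>r$ are on opposite sides of $X$, then $X$ is $X_0$ or $X_0^c$. For any other $X$, one of the factors $(z_i-z_j)^d$ of $\Omega$ annihilates $F_X$.

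\smallskip
{\bf Claim 2}. There exist $k\in\NN$ and $\Theta\in\CC[z_1,\ldots,z_n]$ such that $(z_r-z_n)^kG=\Theta\Omega F$.
\smallskip

Let $I$ be the ideal of $\CC[z_1,\ldots,z_n]$ generated by all $z_i-z_j$ with $i$ and $j$ on the same side of $X_0$. Then $I^d$ annihilates both summands of $G$. For $i\le r<j$, we have $z_i-z_j\equiv z_r-z_n$ modulo $I$. Hence $(z_r-z_n)^e-\Omega\in I$, where $e=dr(n-r)$. Raising this element to the power $d$, we find that $(z_r-z_n)^{ed}-\Theta\Omega\in I^d$ for some $\Theta$. With $k=ed$, we obtain $(z_r-z_n)^kG=\Theta\Omega G=\Theta\Omega F$ by Claim 1.

\smallskip
Thus $\cM$ is invariant under $(z_r-z_n)^kG$. Now replace the variables $\lambda_r$ and $\lambda_n$ by $\lambda=\lambda_{X_0}$ and $\mu=\lambda_{X_0^c}$, keeping the other $\lambda_i$. Then $z_r-z_n$ becomes $\nabla$, and \eqref{eRep} gives
\[
G=\sL_{\mathbf u}(\lambda)\sR_{\mathbf v}(\mu)+\sR_{\mathbf u}(\lambda)\sL_{\mathbf v}(\mu).
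\]
The polynomials $\mathbf u$ and $\mathbf v$ involve disjoint sets of the remaining variables $\lambda_i$. Taking coefficients with respect to these variables, we obtain \eqref{eElim}.
\end{proof}

\subsection{Application to irreducible subalgebras}

Let $\cL\subset\gc_{p|q}$ be infinite and irreducible, and let $\cA=\langle\cL\rangle$. By Theorem \ref{tGr}, $\cA$ is graded simple. The algebra $\cB(\cL)$ projects onto $\cA$ and onto $\cA^\op$, so Lemma \ref{lSub}(a) leaves two possibilities.
\begin{itemize}
\item {\em Type I}: $\cB(\cL)=\cA\oplus\cA^\op$. In this case we put $\overline\cL=\cA$.
\item {\em Type II}: $\cB(\cL)$ is the graph of an even isomorphism $\sigma\colon\cA\to\cA^\op$. Then $\sigma=-\id$ on $\cL$, so the automorphism $\sigma^2$ fixes a generating set of $\cA$, and $\sigma$ is a superinvolution. In this case we put $\overline\cL=\cK(\cA,\sigma)$.
\end{itemize}
In both cases, $\cL\subset\overline\cL$.

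\begin{corollary}\label{cSpan}
Let $\cM$ be an infinite graded $\CC[\partial]$-submodule of $\cL$ and let $k\colon\cB(\cL)\times\cB(\cL)\to\NN$ be any function. Then $\overline\cL$ is contained in the span of the elements
\[
\nabla^{k(u,v)}\,\Gamma_{u,v}(\lambda,\mu)m,\qquad u,v\in\cB(\cL),\quad m\in\cM,\quad\lambda,\mu\in\CC.
\]
\end{corollary}

\begin{proof}
Let $a,b\in\cA$. For Type I, take $u=(a,0)$ and $v=(0,b)$. Then $\Gamma_{u,v}(\lambda,\mu)=\sL_a(\lambda)\sR_b(\mu)$, and Lemma \ref{lSpan} applies.

For Type II, take $u=(a,\sigma(a))$ and $v=(\sigma(b),b)$. On $\cA$, we have $\sR_{\sigma(a)}(\lambda)=\sigma\sL_a(\lambda)\sigma$ and $\sL_{\sigma(b)}(\mu)=\sigma\sR_b(\mu)\sigma$. Since $\sigma(m)=-m$ for $m\in\cM$, it follows that
\[
\Gamma_{u,v}(\lambda,\mu)m=(\id-\sigma)\,\sL_a(\lambda)\sR_b(\mu)m.
\]
By Lemma \ref{lSpan}, the span contains $(\id-\sigma)\cA=\overline\cL$.
\end{proof}

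\begin{corollary}\label{cIdeal}
If $\cM$ is an infinite ideal of $\cL$, then $\cM=\cL=\overline\cL$.
\end{corollary}

\begin{proof}
Choose $k(u,v)$ according to Theorem \ref{tElim}. Then all elements listed in Corollary \ref{cSpan} lie in $\cM$, so $\overline\cL\subset\cM\subset\cL\subset\overline\cL$.
\end{proof}

\section{Infinite Lie conformal algebras with finite modules}\label{sLie}

\subsection{Irreducible subalgebras}

We can now prove the main result.

\begin{theorem}\label{tMain}
Every infinite irreducible subalgebra of $\gc_{p|q}$ is conjugate to one of the following:
\begin{itemize}
\item $\cA(M_N(\CC),P)^{(-)}$ (general linear series);
\item $\cA(\mathsf{Q}(n),P)^{(-)}$, where $p=q=n$ (queer series);
\item $\cK_Q$, where $Q$ is admissible (orthosymplectic and periplectic series).
\end{itemize}
Conversely, all these subalgebras are infinite, irreducible and simple.
\end{theorem}

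\begin{proof}
Let $\cL$ be infinite and irreducible. By Corollary \ref{cIdeal} with $\cM=\cL$, either $\cL=\langle\cL\rangle$ or $\cL=\cK(\langle\cL\rangle,\sigma)$ for a superinvolution $\sigma$. The first assertion now follows from Theorem \ref{tGr} and Proposition \ref{pInv}.

Conversely, let $\cL$ be on the list. If $\cL=\cK_Q$, put $P=Q$ and $\cS=M_N(\CC)$. We claim that
\begin{equation}\label{eValues}
\{a(s_0,t_0)\;|\;a\in\cL\}=\cS\quad\mbox{whenever}\quad s_0+t_0\ne0\ \mbox{ and }\ \det P(t_0)\ne0.
\end{equation}
This is clear for the first two series. For $\cK_Q$, pick $h\in\CC[s,t]$ with $h(s_0,t_0)=1$ and $h(-t_0,-s_0)=0$. If $y\in M_N(\CC)$ is homogeneous and $a=hyQ(t)$, then $\sigma_Q(a)$ vanishes at $(s_0,t_0)$. So $a-\sigma_Q(a)\in\cL$ takes the value $yQ(t_0)$ there, which proves \eqref{eValues}.

Let $U$ be a graded submodule of $V$ containing a homogeneous $v\ne0$. Given $s_0\in\CC$, choose $t_0$ as in \eqref{eValues} with $v(t_0)\ne0$. Since $(a_{t_0-s_0}v)(s_0)=a(s_0,t_0)v(t_0)$, the values of the elements of $U$ at $s_0$ fill $\cS v(t_0)=\CC^N$. This holds for every $s_0$, so the finitely generated $\CC[s]$-module $V/U$ is zero. Thus $\cL$ is irreducible.

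Let $\cM$ be an ideal of $\cL$ containing a homogeneous $m\ne0$. By \eqref{eValues}, there are a homogeneous $a\in\cL$ and $\lambda\in\CC$ with $a_\lambda m\ne0$. Since $\cL$ is closed under multiplication by $(s+t)^2$, the ideal $\cM$ contains
\[
m_j=\big[((s+t)^{2j}a)_\lambda m\big]=\xi^j\,(a_\lambda m)-\eta^j\,(a\circ_\lambda m),\qquad j\ge0,
\]
where $\xi=(2s+\lambda)^2$ and $\eta=(2t-\lambda)^2$. The matrix $m_{j+1}-\eta m_j=(\xi-\eta)\xi^j(a_\lambda m)$ has degree at least $2j$, so the degrees of the $m_j$ are unbounded. Hence every nonzero ideal of $\cL$ is infinite, and $\cL$ is infinite and not abelian. By Corollary \ref{cIdeal}, $\cL$ is simple.
\end{proof}

For $J=1$, we obtain the conjecture of Boyallian, Kac and Liberati.

\begin{corollary}\label{cBKL}
Every infinite subalgebra of $\gc_N$ that acts irreducibly on $\CC[\partial]^N$ is conjugate, by an automorphism of the form \eqref{eConj}, to $\gc_{N,P}$, to $\oc_{N,P}$ with $P^\dagger=P$, or to $\spc_{N,P}$ with $P^\dagger=-P$, where $\det P\ne0$.\qed
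\end{corollary}

\subsection{Lie isomorphisms}

Applying the elimination theorem to the graph of an isomorphism, we obtain a conformal counterpart of the results on Lie homomorphisms in \cite[Section 4]{BBK}.

\begin{theorem}\label{tIso}
Let $\cL\subset\gc_{p|q}$ and $\cL'\subset\gc_{p'|q'}$ be infinite irreducible subalgebras with envelopes $\cA$ and $\cA'$, and let $\theta\colon\cL\to\cL'$ be an isomorphism. Then either $\theta$ extends to an even isomorphism $\cA\to\cA'$, or $-\theta$ extends to an even isomorphism $\cA\to(\cA')^\op$.
\end{theorem}

\begin{proof}
The block diagonal matrices $\mathrm{diag}(a,\theta(a))$, $a\in\cL$, form a subalgebra $\widetilde\cL$ of $\gc_{p+p'|q+q'}$. The algebra $\widetilde\cB=\cB(\widetilde\cL)$ is a subalgebra of $\cB(\cL)\oplus\cB(\cL')$ that projects onto both summands. Let $K'$ be the kernel of its projection onto $\cB(\cL')$.

Suppose that $K'$ projects onto $\cB(\cL)$. Then $(u,0)\in\widetilde\cB$ for all $u\in\cB(\cL)$. Apply Theorem \ref{tElim} to $\widetilde\cL$, with $\cM=\widetilde\cL$. For any $u,v\in\cB(\cL)$, we obtain $k=k(u,v)$ such that
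\[
\mathrm{diag}\big(\nabla^k\Gamma_{u,v}(\lambda,\mu)m,\;0\big)\in\widetilde\cL\quad\mbox{for all}\quad m\in\cL,\ \lambda,\mu\in\CC.
\]
Since $\theta$ is injective, all these elements are zero. This contradicts Corollary \ref{cSpan}.

So the image of $K'$ is a proper graded ideal of $\cB(\cL)$. By Lemma \ref{lSub}(a), $K'$ lies in the kernel $K$ of the projection of $\widetilde\cB$ onto one of $\cA$, $\cA^\op$. Now $K'=K_1'\cap K_2'$, where $K_1'$ and $K_2'$ are the kernels of the projections onto $\cA'$ and $(\cA')^\op$. By Lemma \ref{lSub}(b), $K_i'\subset K$ for some $i$, and $K_i'=K$ because $\widetilde\cB/K_i'$ is graded simple. Hence there is an even isomorphism from one of $\cA$, $\cA^\op$ onto one of $\cA'$, $(\cA')^\op$ that matches the corresponding components of every generator $(a,-a,\theta(a),-\theta(a))$. Each of the four cases gives one of the required extensions.
\end{proof}

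In the rest of this subsection, the gradings are trivial. Recall that $P$ and $P'$ are {\em equivalent} if $P=EP'C$ with $C,E\in\GL_N(\CC[x])$, i.e., if they have the same invariant factors. They are {\em congruent} if this holds with $E=C^\dagger$.

\begin{corollary}\label{cIso}
Algebras belonging to different series among $\gc_{N,P}$, $\oc_{N,P}$ and $\spc_{N,P}$ are not isomorphic. Moreover,
\begin{itemize}
\item $\gc_{N,P}\cong\gc_{N',P'}$ if and only if $N=N'$ and $P'$ is equivalent to $P(x+\alpha)$ or to $P^\dagger(x+\alpha)$ for some $\alpha\in\CC$;
\item $\oc_{N,P}\cong\oc_{N',P'}$ if and only if $N=N'$ and $P$ is congruent to $P'$, and likewise for $\spc_{N,P}$ and $\spc_{N',P'}$.
\end{itemize}
\end{corollary}

\begin{proof}
Suppose $P^\dagger=\ve P$ with $\ve=\pm1$. By Theorems \ref{tMain} and \ref{tKol}, $\langle\cK_P\rangle$ is a left ideal of $\Cend_{N,P}$. It is invariant under $\sigma_P$, so it is a two-sided ideal, and $\langle\cK_P\rangle=\Cend_{N,P}$. Also, $\cK_P\ne\Cend_{N,P}$, since $\cK_P$ contains only one of $P(t)$ and $(s+t)P(t)$. By Theorem \ref{tIso}, the property of coinciding with the envelope is preserved by isomorphisms. This separates the first series from the other two. The first item follows from Theorem \ref{tIso}, Proposition \ref{pIso} and the antiisomorphism $\Cend_{N,P}\to\Cend_{N,P^\dagger}$.

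Let $\theta\colon\cK_P\to\cK_{P'}$ be an isomorphism, where $(P')^\dagger=\ve'P'$. If $-\theta$ extends to an antiisomorphism, we compose the latter with $\sigma_{P'}$. So in either case $\theta$ extends to an isomorphism $\psi$ of the envelopes, and $\psi\sigma_P=\sigma_{P'}\psi$ because both sides agree on $\cK_P$. Write $\psi$ as in Proposition \ref{pIso}; in particular, $N=N'$. The map $\psi\sigma_P$ turns multiplication by $s$ into multiplication by $-t-\alpha$, while $\sigma_{P'}\psi$ turns it into multiplication by $-t+\alpha$. Hence $\alpha=0$. Evaluating both maps at $y^TP(t)$, we get
\[
\ve\,C(s)\,y\,E(t)=\ve'\,E^\dagger(s)\,y\,C^\dagger(t)\quad\mbox{for all}\quad y\in M_N(\CC).
\]
By Lemma \ref{lScalar}, $E^\dagger=\gamma C$ for some $\gamma\in\CC^\times$. Therefore $E=\gamma C^\dagger$, $\ve=\ve'$ and $P=\gamma C^\dagger P'C$. The scalar $\gamma$ can be absorbed into $C$. Conversely, if $P=C^\dagger P'C$, then conjugation by $C$ maps $\cK_P$ onto $\cK_{P'}$.
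\end{proof}

\begin{remark}
Djokovi\'c and Szechtman \cite{DS} proved that two matrices over $\CC[x]$ that both satisfy $P^\dagger=P$, or both satisfy $P^\dagger=-P$, are congruent if and only if they are equivalent. So the second item can also be expressed in terms of invariant factors.
\end{remark}

The next corollary was known in special cases; see, for example, \cite{BKL2} for the subalgebras of $\gc_1$ that contain a Virasoro subalgebra.

\begin{corollary}\label{cMod}
Let $\cL$ be $\gc_{N,P}$, $\oc_{N,P}$ or $\spc_{N,P}$. Every finite irreducible $\cL$-module with nonzero action is free of rank $N$. In a suitable basis, it is given by one of the homomorphisms $\cL\to\gc_N$ of the form
\[
aP(t)\mapsto\tau_\alpha\big(aP(t)\big)\quad\mbox{or}\quad aP(t)\mapsto-\tau_\alpha\big(a^\dagger P^\dagger(t)\big),\qquad\alpha\in\CC.
\]
For $\oc_{N,P}$ and $\spc_{N,P}$, the two formulas coincide.
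\end{corollary}

\begin{proof}
If an element $w$ of a module satisfies $f(\partial)w=0$ with $f\ne0$, then $f(\partial+\lambda)a_\lambda w=0$, and the highest power of $\lambda$ shows that $a_\lambda w=0$. Thus torsion elements are annihilated by $\cL$. It follows that our module is torsion-free, hence free. Since $\cL$ is simple, the module is given by an isomorphism of $\cL$ onto an infinite irreducible subalgebra of some $\gc_{N'}$. Now apply Theorem \ref{tIso} and Proposition \ref{pIso}, using $\langle\cL\rangle=\Cend_{N,P}$. For the last assertion, note that $P^\dagger=\ve P$ and $a^\dagger=-\ve a$ imply $-a^\dagger P^\dagger=aP$.
\end{proof}

\subsection{Algebras with a finite faithful module}

For associative conformal algebras with a finite faithful module, a structure theory was derived in \cite{Ko} from Theorem \ref{tKol}. We conclude with its Lie counterpart.

\begin{theorem}\label{tStr}
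Let $\cL$ be a Lie conformal superalgebra with a finite faithful module. Then $\cL$ has a nilpotent ideal $\cN$ such that
\[
\cL/\cN\cong\cL_0\oplus\cL_1\oplus\cdots\oplus\cL_r,\qquad r\ge0,
\]
where $\cL_0$ is finite and $\cL_1,\ldots,\cL_r$ are among the simple superalgebras listed in Theorem \ref{tMain}.
\end{theorem}

\begin{proof}
We first show, by induction on the rank, that every finite $\cL$-module $W$ has a finite series of submodules in which each factor either has zero action or is free and irreducible. As in the last proof, $\cL$ annihilates torsion elements, so we may assume that $W$ is free and nonzero. Let $U$ be a nonzero submodule of least rank, and let $U_1$ be the submodule spanned over $\CC[\partial]$ by the coefficients of all $a_\lambda w$, $a\in\cL$, $w\in U$. If $U_1=0$, we apply the induction hypothesis to $W/U$. Suppose $U_1\ne0$. For any nonzero submodule $U'\subset U$, the quotient $U/U'$ is a torsion module, so $U_1\subset U'$. Hence $U_1$ is free and irreducible, and we apply the induction hypothesis to $W/U_1$.

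Take such a series in a finite faithful module, and let $\cN$ be the intersection of the kernels of the actions on its factors. If the series has length $l$, then all brackets of $l$ elements of $\cN$ act as zero, so $\cN$ is nilpotent.

Let $K_0$ be the intersection of those kernels for which the image of $\cL$ is finite ($K_0=\cL$ if there are none), and let $K_1,\ldots,K_r$ be the distinct remaining kernels. Put $\cL_i=\cL/K_i$. Then $\cL_0$ is finite, while $\cL_1,\ldots,\cL_r$ are described by Theorem \ref{tMain}. If $i\ge1$ and $j\ne i$, then $K_j\not\subset K_i$: for $j\ge1$ these are distinct maximal ideals, and for $j=0$ the infinite algebra $\cL_i$ cannot be a quotient of $\cL_0$. By Lemma \ref{lSub}(b), $\bigcap_{j\ne i}K_j$ maps onto $\cL_i$. So the image of the embedding $\cL/\cN\to\cL_0\oplus\cdots\oplus\cL_r$ contains $\cL_1,\ldots,\cL_r$. It also projects onto $\cL_0$, so it is the whole direct sum.
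\end{proof}

A simple superalgebra is not nilpotent, and each of its modules with nonzero action is faithful. Hence we obtain the following complement to the classification of finite simple Lie conformal algebras \cite{DK} and superalgebras \cite{FK}.

\begin{corollary}
An infinite simple Lie conformal superalgebra has a finite module with nonzero action if and only if it is isomorphic to one of the superalgebras listed in Theorem \ref{tMain}. In particular, the infinite simple Lie conformal algebras with this property are exactly $\gc_{N,P}$, $\oc_{N,P}$ and $\spc_{N,P}$, and their isomorphism classes are given by Corollary \ref{cIso}.\qed
\end{corollary}

\end{document}
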